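\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introdef}{Definition}
\newtheorem*{hypothesis}{Hypothesis}
\newtheorem*{results}{Results}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Translation and local integrability\\ for the Bessel distributions\\ of a real reductive algebraic group}
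\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Bessel distribution of an irreducible admissible
representation of a real reductive algebraic group is a locally integrable
function. The group need not be connected or quasi-split, and the
representation need not be unitary. The function is locally $L^p$ for
$p<2Q/(2Q-1)$, where $Q$ is the sum of the heights of the positive restricted
roots, counted with multiplicity.

An oscillatory integral settles the unitary principal series. All other
representations are reached by Zuckerman translation and a passage to the limit.
\end{abstract}

\tableofcontents

\part*{Introduction and general notation}
\addcontentsline{toc}{section}{Introduction and general notation}

Harish-Chandra proved that characters are locally integrable functions. This
article proves the same for Bessel distributions over archimedean fields. It
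builds on:

\begin{itemize}
\item[--] Baruch's theorem that a Bessel distribution of a quasi-split group is
a smooth function on the open Bruhat cell \cite{Ba01};
\item[--] the theory of Whittaker vectors in the principal series, due to
Kostant, Wallach, and Casselman, Hecht and Mili\v ci\'c \cite{Ko78,Wa92,CHM};
\item[--] Stevens's decomposition of Kloosterman sums into torus orbits
\cite{St87};
\item[--] Zuckerman translation, by which Ducloux reaches the characters of singular
tempered representations from regular ones \cite[\S\S11--13]{Du02}.
\end{itemize}

\begin{hypothesis}
The group $G$ is an open subgroup of the real points of a linear algebraic group
over $\R$ with reductive identity component. We fix the unipotent radicals
$N\ne\{1\}$ and $\bar N$ of two opposite minimal parabolic subgroups of the
identity component $G_0$ of $G$. We fix unitary characters $\psi$ of $N$ and
$\psi'$ of $\bar N$ which are generic, that is, nontrivial on every simple
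restricted root space.
\end{hypothesis}

Complex groups are included by restriction of scalars. Let $(\pi,V)$ be a
Casselman--Wallach representation of $G$. A \emph{Whittaker vector} is a
distribution vector $\xi$ with $\pi(n)\xi=\psi(n)\xi$ for $n\in N$. A
\emph{Whittaker functional} is a continuous linear form $\eta$ on $V$ with
$\eta\circ\pi(\bar n)=\psi'(\bar n)\eta$ for $\bar n\in\bar N$. Such a pair
defines the \emph{Bessel distribution}
\[
 J_{\xi,\eta}(f)=\eta(\pi(f)\xi),\qquad f\in C_c^\infty(G).
\]
Translating by the long Weyl element gives the usual convention, with $N$ on
both sides. These distributions are the local factors on the spectral side of
the Kuznetsov formula.

Baruch's theorem leaves two questions. Is the function on the open cell
integrable up to the boundary of the cell? If so, does it represent the whole
distribution? Together they form the regularity problem for Bessel
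distributions. Baruch solved its $p$-adic version for $GL_2$ and $GL_3$
\cite{Ba97,Ba04}. Over archimedean fields, it was solved for $GL_2(\R)$ by
Baruch and Mao \cite{BM05} and for $GL_2(\C)$ by Chai and Qi \cite{CQ20}, using
explicit formulas. Buttcane has studied the kernel functions of the Kuznetsov
formula for $SL_3(\R)$ \cite{Bu16}. We know of no earlier archimedean regularity
theorem valid in arbitrary rank.

Theorem \ref{main} answers both questions. The notation is defined below.

\begin{results}
Let $\pi$ be irreducible. Every Bessel distribution of $\pi$ is a function in
$L^p_{\rm loc}(G)$ for $1\le p<2Q/(2Q-1)$. If $G$ is connected and semisimple,
this function satisfies
\[
 |j(\bar n\,m\,a\,n)|\le C\,a^{-(1-\eps)\rho}
\]
on every compact subset of $G$, for every $\eps<1/(2Q)$.
\end{results}

For $SL_2(\R)$ the range is $p<2$, which is optimal. No optimality is claimed in
higher rank. For characters, integrability beyond $L^1$ is studied in
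\cite{GGH}.

The proof has two steps.

\smallskip\noindent\emph{Step 1.} For a unitary principal series, the Bessel
function is formally an integral over the intersection of two opposite open
cells in the flag manifold. Integrals of this kind occur in \cite{Ri12}. Taking
absolute values leads to the function $a^{-\rho}$, which just fails to be
locally integrable. Following Stevens, we gain a power by integrating first
along torus orbits; a single one-parameter group suffices. The gain is useful
only if the phase is large on most of the domain. This is the content of Lemma
\ref{shell}.

\smallskip\noindent\emph{Step 2.} Away from the unitary axis that integral
diverges, and here we use Zuckerman translation, as does \cite{Du02}. Ducloux starts from
parameters where a geometric formula is available. He tensors with a
finite-dimensional representation as in \cite{Zu77}, isolates the extremal term
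by its infinitesimal character, and follows a line in $\fn$-homology through the
translation. Singular parameters are treated as limits of regular ones. We
follow Whittaker vectors through a similar translation. We do not need his descent to
centralizers of elliptic elements. Translation shows that the order of
singularity is bounded by one constant for all generic parameters. That order is
also subharmonic in the parameter, so the bound of Step 1 spreads to every
parameter.

\smallskip
Until Section \ref{statement}, the group $G$ is connected and semisimple. The
letter $C$ denotes constants that may change from line to line.

\begin{introdef}
{\bf (a)} Choose a Cartan involution $\theta$, with fixed group $K$, such that
$\bar N=\theta N$. Write the two parabolic subgroups as $P=LN$ and
$\bar P=L\bar N$, with $L=MA$. Let $W$ be the restricted Weyl group, $w_0\in K$
a representative of its longest element, $\rho$ the half-sum of the roots of
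$\fa$ in $\fn$, and $B$ the Killing form. Let $\|g\|$ be the larger of the
operator norms of $\Ad(g)^{\pm1}$.

{\bf (b)} Let $H_0\in\fa$ take the value $1$ on every simple root, and let
$\g_i$ be the $i$-eigenspace of $\operatorname{ad}H_0$. Put
\[
 Q=2\rho(H_0)=\sum_{i>0}i\dim\g_i,\qquad a_s=\exp((\log s)H_0)\quad(s>0).
\]
The dilations of $N$ are $s\cdot n=a_sna_s^{-1}$. They multiply Haar measure by
$s^Q$. For $n=\exp\sum Z_i$ with $Z_i\in\g_i$, put $|n|=\max_i\|Z_i\|^{1/i}$, so
that $|s\cdot n|=s|n|$. Define $|\bar n|$ in the same way.

{\bf (c)} Write $\psi=e^{iu}$ and $\psi'=e^{iu'}$, where $u:N\to\R$ and
$u':\bar N\to\R$ are homomorphisms. Then $u(\exp Z)=B(Y_\psi,Z)$, where
$Y_\psi=\sum_{\alpha\text{ simple}}Y_\alpha$ and $0\ne Y_\alpha\in\g_{-\alpha}$.
\end{introdef}

\begin{introdef}
{\bf (a)} The open cell is $\Omega=\bar NLN$. For $g=\bar n\,ma\,n\in\Omega$,
put $l(g)=ma$, $a(g)=a$ and $D(g)=a^\rho$. For $l\in L$ we write
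$l^\lambda=a(l)^\lambda$.

{\bf (b)} Put $\cB=G/\bar P$. Densities on $\cB$ are identified with functions
$\Phi$ on $G$ such that $\Phi(gma\bar n)=a^{2\rho}\Phi(g)$. Haar measures are
normalized so that
\[
 \int_\cB\Phi=\int_K\Phi(k)\,dk=\int_N\Phi(n)\,dn
 =\int_{\bar N}\Phi(\bar nw_0)\,d\bar n .
\]
\end{introdef}

\part{Two opposite cells}

This part contains no representation theory beyond finite dimensions. Its
purpose is Proposition \ref{volume}.

\section{The function $D$ and the density $\omega$}

\begin{definition}
{\bf (a)} For each simple root $\alpha$, fix an irreducible finite-dimensional
representation $F_\alpha$ of $G$ with the following properties. Its highest
restricted weight $\varpi_\alpha$ is a positive multiple of the fundamental
weight attached to $\alpha$. Its highest weight space is a line $\C v_\alpha$
fixed by $M$. Such a representation exists by the Cartan--Helgason theorem
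\cite[V.4.1]{He84}. Let $v_\alpha^*\in F_\alpha^*$ be the $\bar N$-fixed vector
with $\langle v_\alpha,v_\alpha^*\rangle=1$.

{\bf (b)} For $c\ge1$, put
$L_c=\{l\in L: l^{\varpi_\alpha}\le c\text{ for all simple }\alpha\}$.
\end{definition}

\begin{lemma}\label{D}
{\bf (a)} The function $D$ extends continuously to $G$. For every compact
$\mathcal K\subset G$ there is $c$ with $l(\mathcal K\cap\Omega)\subset L_c$.

{\bf (b)} The function $D$ is bounded on $L_c$, and
$\|l\|\le C\,D(l)^{-k_0}$ on $L_c$, where $k_0>0$ depends only on $G$.

{\bf (c)} For every $\eps>0$, the function $D^{\eps-1}$ is locally integrable on
$G$.
\end{lemma}

\begin{proof}[Proof of the lemma]
On $\Omega$ we have
\begin{equation}\label{coefficient}
 a(g)^{\varpi_\alpha}=\langle gv_\alpha,v_\alpha^*\rangle .
\end{equation}
Also $\rho$ is a combination of the $\varpi_\alpha$ with positive coefficients.
This gives (a) and (b).

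For (c), the Iwasawa decomposition reduces us to $K$. With the usual notation
$g\in Ke^{H(g)}N$, we have
\[
 \int_KD(k)^{\eps-1}dk=C\int_{\bar N}e^{-(1+\eps)\rho(H(\bar n))}\,d\bar n .
\]
This is a convergent value of Harish-Chandra's $\mathbf c$-function
\cite[IV.6]{He84}.
\end{proof}

\begin{definition}
The maps $n\mapsto n\bar P$ and $\bar n\mapsto\bar nw_0\bar P$ are two charts of
$\cB$, each with complement of measure zero. Let $X$ be their intersection. A
point of $X$ has coordinates $n$ and $\bar n$, related by
\begin{equation}\label{coordinates}
 n=\bar n\,w_0\,m\,b\,\bar n_1,\qquad m\in M,\ b\in A,\ \bar n_1\in\bar N .
\end{equation}
Put $\Delta(n)=D(n^{-1}w_0)$ and $\bar\Delta(\bar n)=D(w_0^{-1}\bar n^{-1})$.
Let $\omega$ be the density $(dn\,d\bar n)^{1/2}$ on $X$.
\end{definition}

Translation by $w_0$ exchanges the two charts. It exchanges $\Delta$ with
$\bar\Delta$, and turns $\psi'$ into a generic character of $N$. So every
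statement below about $(N,u,\Delta)$ also holds for $(\bar N,u',\bar\Delta)$. We
refer to this as \emph{symmetry}.

\begin{lemma}\label{omega}
{\bf (a)} On $X$ we have $\Delta(n)=b^{-\rho}$, $\bar\Delta(\bar n)=b^{\rho}$
and
\[
 \omega=\Delta(n)^{-1}dn=\bar\Delta(\bar n)^{-1}d\bar n .
\]

{\bf (b)} We have $\Delta(lnl^{-1})=l^{2\rho}\Delta(n)$ for $l\in L$. Hence
$\omega$ is $L$-invariant, $\Delta$ is homogeneous of degree $Q$, and
$\Delta(n)\le C|n|^Q$.

{\bf (c)} For $\eps>0$, the measure $\Delta^{\eps-1}dn$ is locally finite on
$N$.
\end{lemma}

\begin{proof}[Proof of the lemma]
By (\ref{coordinates}), $a(n^{-1}w_0)=b^{-1}$ and $a(w_0^{-1}\bar n^{-1})=b$. A
density $\Phi$ satisfies $\Phi(n)=b^{2\rho}\Phi(\bar nw_0)$, so
$d\bar n=b^{2\rho}dn$. This proves (a). Part (b) follows from
$D(l_1gl_2)=l_1^\rho l_2^\rho D(g)$ and $w_0\rho=-\rho$. For (c), apply Lemma
\ref{D} (c) in the open chart $(\bar p,n)\mapsto\bar p\,n^{-1}w_0$ of $G$.
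\end{proof}

\section{The phase is rarely small}

For $Y\in\bar\fp$, let $V_Y$ be the vector field on the chart $N$ induced by the
action of $\exp tY$ on $\cB$. At $n$, it is the left translate of the
$\fn$-component of $\Ad(n^{-1})Y$. If $Y\in\g_{-i}$, then $V_Y$ is polynomial
and raises the degree of homogeneous functions by $i$. In particular $V_Yu$ is
homogeneous of degree $i+1$.

\begin{lemma}\label{nozero}
The functions $V_Yu$, for $Y\in\bar\fp$, have no common zero on
$N\setminus\{1\}$.
\end{lemma}

\begin{proof}[Proof of the lemma]
We have $(V_Yu)(n)=B(\Ad(n)Y_\psi,Y)$. If this vanishes for all $Y\in\bar\fp$,
then $\Ad(n)Y_\psi\in\bar\fn$. But $\Ad(n)Y_\psi-Y_\psi\in\fp$, so $n$ fixes
$Y_\psi$.

For simple roots $\alpha\neq\beta$ we have $[\theta Y_\alpha,Y_\beta]=0$, and
$[\theta Y_\alpha,Y_\alpha]$ is a nonzero multiple of the coroot of $\alpha$. A
suitable combination of the $\theta Y_\alpha$ therefore forms an
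$\mathfrak{sl}_2$-triple with $2H_0$ and $Y_\psi$. So the centralizer of
$Y_\psi$ meets $\fn$ trivially, and $n=1$.
\end{proof}

In the next lemma, the exponent $1/2$ does not depend on $\eps$. This is what
produces a gain.

\begin{lemma}\label{shell}
For every $\eps>0$ there is a finite constant $C_\eps$ such that, for all $R>0$,
\[
 \int_{R\le|n|\le2R}|u(n)|^{-1/2}\Delta(n)^{\eps-1}dn=C_\eps R^{\eps Q-1/2}.
\]
\end{lemma}

\begin{proof}[Proof of the lemma]
Put $\mu=\Delta^{\eps-1}dn$. By homogeneity, it is enough to show that
$|u|^{-1/2}$ is $\mu$-integrable near each $n_0\ne1$. On $X$,
\[
 \mu=(dn)^{(1+\eps)/2}(d\bar n)^{(1-\eps)/2}.
\]
The group $\bar P$ multiplies $d\bar n$ by constants, and $dn$ is a smooth
positive density near $n_0$. So, near $n_0$, small elements of $\bar P$ change
$\mu$ by factors bounded above and below.

By Lemma \ref{nozero}, choose $Y\in\bar\fp$ with $(V_Yu)(n_0)\ne0$. Choose
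relatively compact neighbourhoods $U\subset U'$ of $n_0$ and $t_0>0$ such that,
for $|t|\le t_0$, we have $e^{tY}U\subset U'$ and $|V_Yu|$ is bounded below on
$e^{tY}U'$. Then, for $|t|\le t_0$,
\[
 \int_U|u|^{-1/2}d\mu\le C\int_{U'}|u(e^{-tY}x)|^{-1/2}d\mu(x).
\]
Integrate over $t$. For $x\in U'$, the derivative of $t\mapsto u(e^{-tY}x)$ is
bounded away from zero, so the integral in $t$ is bounded uniformly in $x$.
Finally $\mu(U')<\infty$ by Lemma \ref{omega} (c).
\end{proof}

\begin{proposition}\label{volume}
For all $l\in L$,
\[
 \int_X\bigl(1+|u(l^{-1}nl)|+|u'(\bar n)|\bigr)^{-1/2}\,\omega
 \le C\,D(l)^{1/(2Q)} .
\]
\end{proposition}

\begin{proof}[Proof of the proposition]
Put $n'=l^{-1}nl$ and $t=D(l)^{-1/Q}$. Lemma \ref{omega} gives
\[
 \omega=\Delta(n')^{-1}dn',\qquad \Delta(n')\,\bar\Delta(\bar n)=t^{2Q}.
\]
Consider the part of $X$ where $|n'|\ge|\bar n|$. There
$\Delta(n')\le C|n'|^Q$ and $\bar\Delta(\bar n)\le C|n'|^Q$. Hence
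\[
 |n'|\ge c_0t,\qquad \Delta(n')^{-1}\le C\,t^{-2Q}|n'|^Q,
\]
for a constant $c_0>0$. Fix $\eps$ with $0<2Q\eps<1/2$. By Lemma \ref{shell},
the shell $R\le|n'|\le2R$ contributes at most
\[
 C\,(t^{-2Q}R^Q)^\eps\int_{R\le|n'|\le 2R}|u(n')|^{-1/2}\Delta(n')^{\eps-1}dn'
 =C\,t^{-2Q\eps}R^{2Q\eps-1/2}.
\]
The sum over $R=2^kc_0t$, $k\ge0$, is at most $Ct^{-1/2}$. The part where
$|\bar n|\ge|n'|$ is treated by symmetry.
\end{proof}

\part{Bessel distributions of the principal series}

We now establish rough bounds for all parameters. It matters that their
exponents do not depend on the representation of $M$, because translation changes
that representation.

\section{Whittaker vectors}

\begin{definition}
Let $(\sigma,E_\sigma)$ be a finite-dimensional unitary representation of $M$,
and $\nu\in\fa_\C^*$. Let $I(\sigma,\nu)$ be the representation, by left
translation, on the smooth functions $\Phi:G\to E_\sigma$ with
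\[
 \Phi(gma\bar n)=a^{\rho-\nu}\sigma(m)^{-1}\Phi(g).
\]
Integration over $\cB$ pairs it with $I(\sigma^*,-\nu)$. Its distribution
vectors and its continuous linear forms are thus distribution sections on $\cB$.
\end{definition}

We quote the following results.

\begin{proposition}\label{known}
{\bf (a)} {\rm\cite[15.4.1]{Wa92}, \cite{CHM}.} A Whittaker vector of
$I(\sigma,\nu)$ is determined by its restriction to the chart $N$. This
restriction has the form $n\mapsto\psi(n)^{-1}v$ with $v\in E_\sigma$.

{\bf (b)} {\rm\cite{CHM}.} Every Whittaker functional on a closed
subrepresentation of a Casselman--Wallach representation extends to a Whittaker
functional on the whole representation.

{\bf (c)} {\rm\cite{Ca89}.} Every irreducible Casselman--Wallach representation
is isomorphic to a closed subrepresentation of some $I(\sigma,\nu)$ with $\sigma$
irreducible.

{\bf (d)} {\rm\cite{KS80}.} For fixed $\sigma$, and $\nu$ outside a set of
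measure zero, $I(\sigma,\nu)\simeq I(w\sigma,w\nu)$ for all $w\in W$. In
particular, $I(\sigma,\nu)$ is then isomorphic to the representation induced from
$P$ with the same parameters.
\end{proposition}

Holomorphic continuation of Jacquet integrals is also known \cite{Wa92}. We
reprove it in order to control the order of the distributions. The
regularization is a stable integral, in the spirit of \cite{LM13}. Fix
$\chi\in C_c^\infty(N)$ equal to $1$ near $1$. For a function $\beta$ on $N$,
put $\beta_R(n)=\beta(R^{-1}\cdot n)$.

\begin{lemma}\label{jacquet}
Let $v\in E_\sigma$. As $R\to\infty$, the sections $\chi_R\psi^{-1}v$ converge
to a Whittaker vector $\xi_v$ of $I(\sigma,\nu)$, which is entire in $\nu$. For
$|\Re\nu|\le r$, its order as a distribution on $K$ is bounded in terms of $r$
and $G$ only. Its norm is locally bounded in $\nu$.
\end{lemma}

\begin{proof}[Proof of the lemma]
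For $\Phi\in I(\sigma^*,-\nu)$, $\beta\in C_c^\infty(N\setminus\{1\},E_\sigma)$
and $R\ge1$, put
\[
 S_R(\Phi,\beta)=\int_N\langle\beta_R(n),\Phi(n)\rangle\,e^{-iu(n)}dn .
\]
Since $\sigma$ is unitary, $|S_R(\Phi,\beta)|\le CR^{k}\sup_K|\Phi|$, where $k$
depends only on $r$ and $G$.

Let $Y$ run over a graded basis of $\bar\fp$, with $Y\in\g_{-i(Y)}$. The
transformation law of $\Phi$ gives, on $N$,
\[
 V_Y\Phi=-Y\Phi+A_Y\Phi .
\]
Here $Y\Phi$ is the action of $Y$ in the representation. The matrix $A_Y(n)$ is
given by the action of the $\fl$-component of $\Ad(n^{-1})Y$. It is polynomial
of degree $i(Y)$ for the dilations, and affine in $\nu$. The divergence of $V_Y$
is also homogeneous of degree $i(Y)$.

By Lemma \ref{nozero}, write $\beta=\sum_Y(V_Yu)\beta^Y$ with
$\beta^Y\in C_c^\infty(N\setminus\{1\},E_\sigma)$. Then
\[
 \beta_R\,e^{-iu}=i\sum_YR^{-i(Y)-1}(\beta^Y)_R\,V_Y(e^{-iu}).
\]
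Integration by parts gives
\[
 S_R(\Phi,\beta)=\sum_Y\Bigl(R^{-1}S_R(\Phi,\beta_1^Y)
 +R^{-i(Y)-1}S_R(Y\Phi,\beta_2^Y)\Bigr),
\]
where $\beta_1^Y,\beta_2^Y$ are test functions of the same kind, independent of
$R$ and affine in $\nu$. After $k+1$ iterations,
$|S_R(\Phi,\beta)|\le CR^{-1}\|\Phi\|_{C^{k+1}(K)}$.

Now $R\,\partial_R(\chi_Rv)=\beta_R$ for one such $\beta$. Integrating against
$dR/R$ proves convergence, holomorphy and the bound on the order. For $\Re\nu$
in an open cone, the untruncated integral converges absolutely and is
$\psi$-equivariant. Equivariance for all $\nu$ follows by analytic continuation.
\end{proof}

By symmetry, each $v'\in E_\sigma^*$ gives a Whittaker functional $\eta_{v'}$.
On the second chart it is the section $\bar nw_0\mapsto\psi'(\bar n)v'$. By
Proposition \ref{known} (a), the $\xi_v$ and the $\eta_{v'}$ are all the
Whittaker vectors and functionals of $I(\sigma,\nu)$. We write
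$J_\nu=J_{\xi_v,\eta_{v'}}$, with $\sigma,v,v'$ understood.

\section{Polynomial bounds on the open cell}

Smoothness on $\Omega$ is Baruch's theorem in the quasi-split case. We need a
quantitative form of it.

\begin{lemma}\label{rough}
Let $\sigma$ be irreducible. The restriction of $J_\nu$ to $\Omega$ is a smooth
function $j_\nu$, with $j_\nu(\bar nln)=\psi'(\bar n)\psi(n)j_\nu(l)$. For each
$l$, the function $\nu\mapsto j_\nu(l)$ is entire. For each $r$ there is
$\kappa(r)$, independent of $\sigma$, such that
\[
 |j_\nu(l)|\le C\|l\|^{\kappa(r)}\qquad(l\in L,\ |\Re\nu|\le r),
\]
with $C$ locally bounded in $\nu$.
\end{lemma}

\begin{proof}[Proof of the lemma]
The exponents $k_1,k_2,\dots$ below depend only on $G$ and $r$. The constants
may depend on $\sigma,v,v'$, and are locally bounded in $\nu$.

On $K\times K$, the operator $\pi(f)$ has a kernel
$\int_{\bar P}f(k\bar pk'^{-1})\tau(\bar p)\,d\bar p$, with
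$\|\tau(\bar p)\|\le\|\bar p\|^{k_1}$. By Lemma \ref{jacquet},
\[
 |J_\nu(f)|\le C\sup_{g,\partial}\|g\|^{k_2}|\partial f(g)|,
\]
where $\partial$ runs over products of at most $k_2$ left or right invariant
basis vector fields.

By equivariance, $J_\nu=\psi'\otimes j_\nu\otimes\psi$ on
$\bar N\times L\times N$, for a distribution $j_\nu$ on $L$. In these
coordinates, the invariant vector fields of $G$ have coefficients that are
polynomial in $\bar n$, $n$ and $\Ad(l)^{\pm1}$. Test $J_\nu$ on products
$f_1(\bar n)f_2(l)f_3(n)$, with $f_1,f_3$ fixed. We find that, on a ball of fixed
radius about $l_0\in L$, the distribution $j_\nu$ has order at most $k_2$ and
norm at most $C\|l_0\|^{k_3}$.

Let $p$ be a real homogeneous invariant polynomial on $\g\simeq\g^*$ whose real
zeros are the nilpotent elements. A sum of suitable even powers of the basic
invariants will do. Since all elements of $\fl$ are semisimple, $p$ has no zero
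on $\fl\setminus\{0\}$. Let $z$ be a central element of $U(\g_\C)$ with symbol
$p$. It acts on $I(\sigma,\nu)$ by a scalar $c(\nu)$, polynomial in $\nu$. Write
$z=\sum\bar x_iy_ix_i$ with $\bar x_i,y_i,x_i$ monomials in $\bar\fn,\fl,\fn$
respectively. Then
\[
 \sum_i d\psi'(\Ad(l)\bar x_i)\,d\psi(x_i)\,(y_ij_\nu)(l)=c(\nu)j_\nu(l).
\]
The principal part of this equation is left invariant with symbol $p|_\fl$, so it
is elliptic. The lower-order coefficients and their invariant derivatives are
$O(\|l\|^{k_4})$.

Rescale the ball of radius $\|l_0\|^{-k_4}$ about $l_0$ to a fixed size. The
resulting equations form a bounded, uniformly elliptic family. The interior
estimate for distribution solutions shows that $j_\nu$ is smooth and that
$|j_\nu(l_0)|\le C\|l_0\|^{k_5}$. It also bounds derivatives locally uniformly in
$\nu$. So holomorphy with values in distributions implies pointwise holomorphy.
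\end{proof}

\part{The unitary principal series}

In this part $\sigma$ is irreducible and $\nu\in i\fa^*$. We fix $v,v'$ and write
$\xi=\xi_v$, $\eta=\eta_{v'}$. Constants are locally bounded in $\nu$.

\section{Smoothing along the dilations}

For $\varphi\in C_c^\infty(\R_{>0})$, put
\[
 \xi^\varphi=\int\varphi(s)\,\pi(a_s)\xi\,\frac{ds}s,\qquad
 \eta^\varphi=\int\varphi(s)\,\eta\circ\pi(a_s)\,\frac{ds}s .
\]
Convergence statements like the next one are used in \cite{BP20} to regularize
Whittaker periods of tempered representations.

\begin{lemma}\label{smooth}
The distributions $\xi^\varphi$ and $\eta^\varphi$ are integrable sections on
$\cB$. They are given by the pointwise averages on the respective charts.
\end{lemma}

\begin{proof}[Proof of the lemma]
By symmetry we treat only $\xi^\varphi$. By Lemma \ref{jacquet}, it is the limit
as $R\to\infty$ of the sections
\[
 n\longmapsto\int\varphi(s)\,a_s^{\nu-\rho}\,\chi_{Rs}(n)\,e^{-iu(n)/s}\,v\,
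 \frac{ds}s .
\]
The derivative $s\,\partial_s\chi_{Rs}(n)$ is bounded uniformly in $R,s,n$. One
integration by parts bounds these sections by $C(1+|u(n)|)^{-1}$.

Let $\Phi_0\in I(1,0)$ be equal to $1$ on $K$. Every smooth section of
$I(\sigma^*,-\nu)$ is bounded by a multiple of $\Phi_0$. So by dominated
convergence it suffices to prove
\begin{equation}\label{integrable}
 \int_N(1+|u(n)|)^{-1}\Phi_0(n)\,dn<\infty .
\end{equation}
The function $\Phi_0$ is at most $1$ on $N$ and on $\bar Nw_0$. By
(\ref{coordinates}), $\Phi_0(n)=\Delta(n)^{-1}\Phi_0(\bar nw_0)$. Hence
$\Phi_0(n)\le\Delta(n)^{\eps-1}$ for $0<\eps\le1$. Take $\eps Q<1/2$. The region
$|n|\le1$ is compact, and the sum over the shells $R=2^k$, $k\ge0$, converges by
Lemma \ref{shell}. This proves (\ref{integrable}).
\end{proof}

\section{Regularity on the unitary axis}

\begin{proposition}\label{unitary}
For $\nu\in i\fa^*$ and all $g\in\Omega$,
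\[
 |j_\nu(g)|\le C\,D(g)^{-1+1/(2Q)} .
\]
Moreover $J_\nu(f)=\int_\Omega f(g)j_\nu(g)\,dg$ for all $f\in C_c^\infty(G)$.
\end{proposition}

\begin{proof}[Proof of the proposition]
For $g\in\Omega$, let $E_g$ be the pointwise pairing of the sections $\pi(g)\xi$
and $\eta$. It is a density defined almost everywhere on $\cB$. For $l=m_0a\in L$,
in the coordinates (\ref{coordinates}),
\[
 E_l=l^{\nu-\rho}\,b^\nu\,\langle\sigma(mm_0)v,v'\rangle\,
 e^{i(u'(\bar n)-u(l^{-1}nl))}\,\omega .
\]
The action of $a_s$ on $X$ preserves $m$ and $\omega$, and replaces $b$ by
$ba_s^{-2}$. It multiplies $u(l^{-1}nl)$ by $s$ and $u'(\bar n)$ by $s^{-1}$.

For $\varphi\in C_c^\infty(\R_{>0})$, put
$E_l[\varphi]=\int\varphi(s)\,a_s^*E_l\,ds/s$. For real $x,y$, van der Corput's
lemma gives
\[
 \Bigl|\int\varphi(s)\,s^{-2\nu(H_0)}e^{i(y/s-xs)}\frac{ds}s\Bigr|
 \le C(\varphi)\,(1+|x|+|y|)^{-1/2},
\]
where $C(\varphi)$ is a continuous seminorm. Indeed, on a fixed compact interval,
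the first derivative of the phase is comparable to $|x|+|y|$ when $|y|$ is small
relative to $|x|$. Otherwise the second derivative is. Proposition \ref{volume}
now yields
\begin{equation}\label{absolute}
 \int_X|E_l[\varphi]|\le C\,C(\varphi)\,D(l)^{-1+1/(2Q)} .
\end{equation}
Thus $\varphi\mapsto\int_XE_l[\varphi]$ is a distribution on $\R_{>0}$. It is
dilation invariant, because integration over $X$ is invariant under $a_s$. So
there is a number $h(l)$ such that
\begin{equation}\label{h}
 \int_XE_l[\varphi]=h(l)\int\varphi(s)\frac{ds}s\qquad\text{for all }\varphi .
\end{equation}
Extend $h$ to $\Omega$ by $h(\bar nln)=\psi'(\bar n)\psi(n)h(l)$. It is
measurable, and $|h|\le CD^{-1+1/(2Q)}$ by (\ref{absolute}). By Lemma \ref{D} (c)
it is locally integrable on $G$. It remains to prove $J_\nu=h$.

Let $\varphi_1,\varphi_2\in C_c^\infty(\R_{>0})$. By Lemma \ref{smooth} and
Fubini's theorem, the distribution
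$f\mapsto\eta^{\varphi_1}(\pi(f)\xi^{\varphi_2})$ is a locally integrable
function. Its value at almost every $g$ is the integral over $\cB$ of the density
\[
 \iint\varphi_1(s)\varphi_2(t)\,a_s^*E_{a_sga_t}\,\frac{ds}s\frac{dt}t .
\]
Write $g=\bar n_0ln_0$. Equivariance gives
\[
 a_s^*E_{a_sga_t}
 =\psi'(a_s\bar n_0a_s^{-1})\,\psi(a_t^{-1}n_0a_t)\;
 (\bar n_0)_*\,a_s^*E_{la_{st}} .
\]
Substitute $r=st$. The density becomes
$(\bar n_0)_*\int E_{la_r}[\varphi^r]\,dr/r$, where
\[
 \varphi^r(s)=\varphi_1(s)\,\varphi_2(r/s)\,\psi'(a_s\bar n_0a_s^{-1})\,
 \psi(a_{r/s}^{-1}n_0a_{r/s}).
\]
Here $r$ stays in a compact set. By (\ref{absolute}) we may integrate over $X$
first. By (\ref{h}) the result is
\[
 \iint\varphi_1(s)\varphi_2(t)\,h(a_sga_t)\,\frac{ds}s\frac{dt}t .
\]
So $J_\nu$ and $h$ have the same two-sided averages, as distributions on all of
$G$. Letting $\varphi_1,\varphi_2$ tend to the Dirac mass at $1$ gives $J_\nu=h$.
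In particular $j_\nu=h$ almost everywhere. The bound holds everywhere on $\Omega$
by continuity of $j_\nu$.
\end{proof}

\part{The regularity theorem}

\section{Statement}\label{statement}

In this section $G$ is any group satisfying the Hypothesis, and $Q$ is the
integer attached to $[\g,\g]$.

\begin{theorem}\label{main}
Let $J$ be a Bessel distribution of an irreducible Casselman--Wallach
representation of $G$.

{\bf (a)} The distribution $J$ is a function in $L^p_{\rm loc}(G)$ for every $p$
with $1\le p<2Q/(2Q-1)$.

{\bf (b)} Suppose $G$ is connected and semisimple. Then $J$ is integration
against a smooth function $j$ on $\Omega$. For every compact
$\mathcal K\subset G$ and every $\eps$ with $0<\eps<1/(2Q)$, there is $C$ such
that
\[
 |j(g)|\le C\,D(g)^{\eps-1}\qquad(g\in\mathcal K\cap\Omega).
\]
\end{theorem}

Integrating in the coordinates $\bar N\times L\times N$ gives the following
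consequence.

\begin{corollary}
In case (b), for every $f\in C_c^\infty(G)$, including those whose support meets
the small cells,
\[
 J(f)=\int_L j(l)\Bigl(\int_{\bar N\times N}f(\bar nln)\,\psi'(\bar n)\psi(n)\,
 d\bar n\,dn\Bigr)\,l^{2\rho}\,dl ,
\]
with absolute convergence and a suitable Haar measure $dl$. In particular, if
all the inner integrals vanish, then $f$ is annihilated by every Bessel
distribution of an irreducible representation.
\end{corollary}

\begin{remark}
{\bf (1)} For $SL_2(\R)$ we have $Q=1$ and $D(g)=|g_{11}|$. For suitable
$\psi,\psi'$, the function $j$ is $|g_{11}|^{-1}$ times a classical oscillating
Bessel function whose argument is proportional to $|g_{11}|^{-1}$; see
\cite{BM05}. Its amplitude near the small cell is $|g_{11}|^{-1/2}$, so it is not
locally $L^2$.

{\bf (2)} For $GL_n(\R)$ we have $Q=(n^3-n)/6$.

{\bf (3)} The range of $p$ does not depend on how far the representation is from
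being tempered.
\end{remark}

\begin{proof}[Beginning of the proof of the theorem]
Part (b) implies (a) for connected semisimple groups. Indeed, given $p$, choose
$\eps<1/(2Q)$ with $p(1-\eps)<1$ and apply Lemma \ref{D} (c).

Now let $G$ be general. The restriction of $\pi$ to $G_0$ is a finite direct sum
of irreducible representations. Each component of $G$ contains an element
$\gamma$ normalizing $N$, and $\pi(\gamma)\xi$ is a Whittaker vector for another
generic character. So $g\mapsto J(g\gamma)$, on $G_0$, is a finite sum of Bessel
distributions of irreducible representations of $G_0$. Next, $G_0$ is a finite
quotient of the product of its connected centre and its derived group, and the
centre acts by a character on each summand. Hence it is enough to prove (b).

From now on $G$ is again connected and semisimple. By Proposition \ref{known}
(c), embed $\pi$ in some $I(\sigma,\nu)$. Then $\xi$ is a Whittaker vector of
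$I(\sigma,\nu)$, and $\eta$ extends by Proposition \ref{known} (b). Therefore
$J=J_\nu$ for suitable $v,v'$.
\renewcommand{\qedsymbol}{$\cdots$}
\end{proof}

\section{Translation of Whittaker vectors}

Let $\Lambda\subset\fa^*$ be the lattice generated by the restricted weights of
the $F_\alpha$. It is stable under $W$.

\begin{definition}
Call $\nu$ \emph{generic} if $\Im\nu$ is orthogonal to no restricted root, and if
the conclusion of Proposition \ref{known} (d) holds for every irreducible
$\sigma$ at every point of $\pm W\nu+\Lambda$.
\end{definition}

Almost every $\nu$ is generic. The generic set is stable under $W$ and under
translation by $\Lambda$. For a restricted weight $\mu$ of $F_\alpha$, let
$F_\alpha[\mu]$ be its weight space, viewed as a representation of $M$.

The next proposition is a distributional form of the difference equations for
Whittaker functions; compare \cite{DE15}. We do not need their coefficients. We
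only need to know that the extremal term can be prescribed.

\begin{proposition}\label{translation}
Let $\sigma$ be irreducible, $\nu$ generic, and $\alpha$ a simple root. Every
Bessel distribution $J$ of $I(\sigma,\nu)$ can be written
\[
 J=\langle gv_\alpha,v_\alpha^*\rangle\,J'-\sum_{\mu\ne\varpi_\alpha}J^\mu .
\]
Here $J'$ is a Bessel distribution of $I(\sigma,\nu-\varpi_\alpha)$, and $J^\mu$
is a Bessel distribution of
$I(\sigma\otimes F_\alpha[\mu],\nu-\varpi_\alpha+\mu)$.
\end{proposition}

\begin{proof}[Proof of the proposition]
Drop the index $\alpha$ from $F_\alpha$ and $\varpi_\alpha$. Put $\nu'=\nu-\varpi$
and $I'=I(\sigma,\nu')$. The weight filtration of $F$ gives a filtration of
$I'\otimes F$, with subquotients $I_\mu=I(\sigma\otimes F[\mu],\nu'+\mu)$. Note
that $I_\varpi=I(\sigma,\nu)$.

Different $I_\mu$ have no infinitesimal character in common. Indeed, the
parameter of any such character has imaginary part $\Im\nu$, relative to the real
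span of the roots of $\g_\C$. An element of the complex Weyl group carrying one
parameter to another must fix $\Im\nu$. It is therefore a product of reflections
in roots of $\mathfrak m_\C$, and it fixes $\fa$ pointwise. It follows that
$I'\otimes F=\bigoplus_\mu I_\mu$.

Let $\xi'$ and $\eta'$ be a Whittaker vector and a Whittaker functional of $I'$.
Since $v_\alpha$ is fixed by $N$ and $v_\alpha^*$ by $\bar N$, the tensors
$\xi'\otimes v_\alpha$ and $\eta'\otimes v_\alpha^*$ are a Whittaker vector and a
Whittaker functional of $I'\otimes F$. Let $\xi_\mu$ and $\eta_\mu$ be their
components. Then
\[
 \langle gv_\alpha,v_\alpha^*\rangle\,J_{\xi',\eta'}
 =\sum_\mu J_{\xi_\mu,\eta_\mu}.
\]
It remains to show that $\xi'\mapsto\xi_\varpi$ and $\eta'\mapsto\eta_\varpi$ are
onto. All four Whittaker spaces have dimension $\dim\sigma$, so it suffices to
prove injectivity.

The summand $I_\varpi$ is the quotient attached to $F\to F/\bar\fn F$. The
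projection onto it is
\[
 \Phi\otimes y\longmapsto
 \bigl(g\mapsto\langle g^{-1}y,v_\alpha^*\rangle\,\Phi(g)\bigr).
\]
For $y=v_\alpha$, the scalar factor equals $1$ on $N$. So $\xi_\varpi$ and $\xi'$
have the same restriction to $N$. By Proposition \ref{known} (a), the first map is
injective.

For the second, use genericity to realize the contragredient of $I'$ as induced
from $P$, with parameters $(\sigma^*,-\nu')$. Tensor it with $F^*$. The quotient
attached to $F^*\to F^*/\fn F^*$ has parameters $(\sigma^*,-\nu)$. By its
infinitesimal character, it is the summand dual to $I_\varpi$. The projection onto
it multiplies $\eta'$ by $g\mapsto\langle v_\alpha,g^{-1}v_\alpha^*\rangle$, which
equals $1$ on $\bar N$. Proposition \ref{known} (a), with $P$ and $\bar P$
exchanged, shows that the second map is injective.
\end{proof}

\begin{proposition}\label{uniform}
There is $\kappa_0\ge1$, depending only on $G$, with the following property. For
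every irreducible $\sigma$, every generic $\nu$, all $v,v'$ and every $c\ge1$,
there is $C$ such that
\[
 |j_\nu(l)|\le C\,D(l)^{-\kappa_0}\qquad(l\in L_c).
\]
\end{proposition}

\begin{proof}[Proof of the proposition]
Let $x\in\fa^*$ be dominant. Choose a simple root $\alpha$ for which
$\langle x,\alpha\rangle$ is largest. Then $\langle x,\alpha\rangle\ge c_1|x|$ and
$\langle x,\varpi_\alpha\rangle\ge c_1|x|$, where $c_1>0$ depends only on $G$.

The vector $v_\alpha$ is killed by $\g_{-\beta}$ for every simple $\beta\ne\alpha$.
So, for each weight $\mu\ne\varpi_\alpha$ of $F_\alpha$, the difference
$\varpi_\alpha-\mu-\alpha$ is a nonnegative combination of simple roots. Hence
$\langle x,\varpi_\alpha-\mu\rangle\ge c_1|x|$. Consequently there is $r_0$,
depending only on $G$, such that for $|x|>r_0$,
\begin{equation}\label{smaller}
 |x-\varpi_\alpha|^2\le|x|^2-1,\qquad
 |x-\varpi_\alpha+\mu|^2\le|x|^2-1\quad(\mu\ne\varpi_\alpha).
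\end{equation}

Put $\kappa_0=\max(1,k_0\kappa(r_0))$. We argue by induction on the integer part
of $|\Re\nu|^2$, for all $\sigma$ at once. If $|\Re\nu|\le r_0$, use Lemma
\ref{rough} and Lemma \ref{D} (b).

Otherwise, Proposition \ref{known} (d) lets us assume that $x=\Re\nu$ is dominant.
Apply Proposition \ref{translation} with the root $\alpha$ chosen above, and
decompose each $\sigma\otimes F_\alpha[\mu]$ into irreducibles. All parameters on
the right-hand side are generic. By (\ref{smaller}), the induction hypothesis
applies to them. By (\ref{coefficient}), the factor
$\langle lv_\alpha,v_\alpha^*\rangle$ is at most $c$ on $L_c$. So the exponent
$\kappa_0$ is preserved.
\end{proof}

\section{Passage to all parameters}

\begin{proof}[End of the proof of the theorem]
Fix $\sigma,v,v'$ and $c$. Put $T(l)=-\log D(l)$. For $l\in L_c$ with $T(l)\ge1$,
define
\[
 q_l(\nu)=\frac{\log|j_\nu(l)|}{T(l)} .
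\]
By Lemma \ref{rough}, each $q_l$ is plurisubharmonic on $\fa_\C^*$, or identically
$-\infty$. By Lemma \ref{rough} and Lemma \ref{D} (b), the family $(q_l)$ is
bounded above on every compact set. All limits below are taken as
$T(l)\to\infty$ with $l\in L_c$.

\smallskip\noindent\emph{The bound $\kappa_0$ holds at every parameter.} We claim
that, for every compact $\mathcal C\subset\fa_\C^*$,
\begin{equation}\label{everywhere}
 \limsup\ \sup_{\mathcal C}q_l\le\kappa_0 .
\end{equation}
Take any sequence $l_k$ with $T(l_k)\to\infty$. The nonnegative plurisubharmonic
functions $\max(q_{l_k}-\kappa_0,0)$ are locally uniformly bounded. By Proposition
\ref{uniform} they tend to $0$ almost everywhere. So they tend to $0$ in
$L^1_{\rm loc}$. The sub-mean value inequality makes the convergence locally
uniform. This proves (\ref{everywhere}).

\smallskip\noindent\emph{The bound of the unitary axis holds at every parameter.}
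Put $\kappa_1=1-1/(2Q)$. By Proposition \ref{unitary}, for every compact
$\mathcal C'\subset i\fa^*$,
\begin{equation}\label{axis}
 \limsup\ \sup_{\mathcal C'}q_l\le\kappa_1 .
\end{equation}
Let $\nu=x+iy$ range over a compact set $\mathcal C$, with $x,y\in\fa^*$. Consider
the subharmonic function $z\mapsto q_l(zx+iy)$ on the half-disc $|z|\le R$,
$\Re z\ge0$, where $R>1$. On the diameter, $zx+iy$ is imaginary and (\ref{axis})
applies. On the arc, (\ref{everywhere}) applies. Both hold uniformly for
$\nu\in\mathcal C$. Let $\beta_R$ be the harmonic measure of the arc seen from
$z=1$. The maximum principle gives
\[
 \limsup\ \sup_{\mathcal C}q_l\le(1-\beta_R)\kappa_1+\beta_R\kappa_0 .
\]
As $R\to\infty$ we have $\beta_R\to0$, while $\kappa_0$ does not depend on $R$.
The left side is therefore at most $\kappa_1$.

By Lemma \ref{D} (b), the part of $L_c$ where $T$ is below a given bound is
relatively compact in $L$. On that part Lemma \ref{rough} applies. Hence, for
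$0<\eps<1/(2Q)$,
\begin{equation}\label{final}
 |j_\nu(l)|\le C\,D(l)^{\eps-1}\qquad(l\in L_c,\ \nu\in\mathcal C).
\end{equation}
With Lemma \ref{D} (a), this is the estimate in (b).

\smallskip\noindent\emph{There is no term supported on the small cells.} Let
$f\in C_c^\infty(G)$. By (\ref{final}) and Lemma \ref{D} (c), the integral
$\int_\Omega f\,j_\nu\,dg$ converges, with an integrable majorant that is locally
uniform in $\nu$. It is therefore entire in $\nu$. So is $J_\nu(f)$, by Lemma
\ref{jacquet}. The two functions agree on $i\fa^*$ by Proposition \ref{unitary},
hence on all of $\fa_\C^*$. This proves (b), and the theorem.
\end{proof}

\section*{Index of notation}
\addcontentsline{toc}{section}{Index of notation}

\begin{tabular}{ll}
$\psi,\ \psi',\ J_{\xi,\eta}$ & Introduction\\
$a_s,\ H_0,\ Q,\ u,\ u',\ |n|,\ \|g\|$ & Definition 1\\
$\cB,\ D,\ \Omega$ & Definition 2\\
$F_\alpha,\ \varpi_\alpha,\ L_c,\ X,\ \Delta,\ \bar\Delta,\ \omega$ & Section 1\\
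$V_Y$ & Section 2\\
$I(\sigma,\nu),\ \xi_v,\ \eta_{v'},\ J_\nu$ & Section 3\\
$j_\nu,\ \kappa(r)$ & Section 4\\
$\xi^\varphi,\ \eta^\varphi$ & Section 5\\
$\Lambda,\ F_\alpha[\mu],\ \kappa_0$ & Section 8
\end{tabular}

\end{document}
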